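# THE INDICES OF 2-SUPERTRANSITIVE FINITE DEPTH SUBFACTORS ACCUMULATE ONLY AT SQUARES

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classification of small index subfactors shows that, just above 4, the indices of finite depth subfactors are sporadic. We prove that for 2-supertransitive subfactors this remains true at every index. Below any bound, all but finitely many of their indices belong to the Jones–Wenzl series $\sin^2(N\pi/\ell)/\sin^2(\pi/\ell)$. The main step is a subfactor version of Larsen's alternative: a 2-supertransitive planar algebra is Temperley-Lieb, or comes from $SU(N)$, or has property (T). The proof combines quadratic tangles with half-braidings. A number theoretic argument then turns spectral gaps into gaps between indices.

## 1. Introduction

Below 4, the index of a subfactor is one of the numbers $4\cos^2(\pi/\ell)$ [Jon83]. Between 4 and 5, only five numbers are indices of finite depth subfactors [MS10, MPPS10, IJMS11, PT10]. The subfactors at these five indices are all 2-supertransitive, meaning that for the inclusion $\mathcal N\subset\mathcal M$ the bimodule $L^2\mathcal M\ominus L^2\mathcal N$ is irreducible. In this paper we show that the indices of such subfactors stay sporadic however far one goes.

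We first fix some terminology. A subfactor planar algebra $\mathcal P$ is *$s$-supertransitive* if its $s$-box space is spanned by Temperley-Lieb diagrams. We write $\mathcal H(N,\kappa)$ for the planar algebra of the vector representation of quantum $SU(N)$ at parameter $\kappa$. For $\kappa=e^{\pi i/\ell}$ this is the planar algebra of Wenzl's subfactor [Wen88]. It is 2-supertransitive, has finite depth, and has index $\sin^2(N\pi/\ell)/\sin^2(\pi/\ell)$. For $\kappa=1$ it consists of the $SU(N)$-intertwiners of $\mathbb C^N\otimes\overline{\mathbb C^N}\otimes\mathbb C^N\otimes\cdots$ and has index $N^2$.

**Theorem 1.1.** *For every $D$ there is a finite set $E_D$ with the following property. If a 2-supertransitive finite depth subfactor has index in $(4,D]\setminus E_D$, then its planar algebra contains $\mathcal H(N,e^{\pi i/\ell})$ for some $N\ge3$ and $\ell\ge N+3$. In particular, its index is $\sin^2(N\pi/\ell)/\sin^2(\pi/\ell)$.*

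**Corollary 1.2.** *The limit points of the set of indices of 2-supertransitive finite depth subfactors are exactly $4,9,16,25,\dots$. For every $D$, only finitely many numbers in $(4,D]$ are indices of 3-supertransitive finite depth subfactors.*

Some hypothesis is needed, since tensor products with the Jones subfactors produce other limit points, such as 8. The theorem bounds the number of exceptional indices. It does not bound the number of subfactors at each one, and our proof does not compute $E_D$.

The complete classification currently stops at index $5\frac14$ [AMP15]. Earlier finiteness results beyond that point fix the shape of the principal graph, as for vines [CMS11] and spiders [CG15], or assume skein relations, as in [JLR19]. Theorem 1.1 does neither. Exotic fusion categories are now known to occur in infinite families [Hua26, GSY26], with dimensions tending to infinity. For 2-supertransitive subfactors, Theorem 1.1 says that exotic indices can only run off to infinity in this way.

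We deduce Theorem 1.1 from a uniform version of the following result, which makes no assumption on depth.

**Theorem 1.3.** *A 2-supertransitive subfactor planar algebra is Temperley-Lieb, or is $\mathcal H(N,1)$ for some $N\geq3$, or has property (T).*

This is modelled on Larsen's alternative [Kat04]: a compact subgroup of $PU(N)$ acting irreducibly on $\mathfrak{sl}_N$ is finite or is all of $PU(N)$. The third case includes infinite depth examples, such as $\mathcal H(N,\kappa)$ with $N\ge3$ and $\kappa>1$ [Ara18, PV15]. Since an amenable subfactor with property (T) has finite depth [Pop99], the $\mathcal H(N,1)$ with $N\ge2$ are the only amenable 2-supertransitive planar algebras of infinite depth.

We prove Theorem 1.3 in §4. Almost invariant vectors give a cocycle, and positivity forces this cocycle to produce a triple crossing. For Theorem 1.1 we must also exclude sequences of subfactors which converge to Temperley-Lieb. The next theorem does this. Admissible numbers are defined in §2; they include the positive eigenvalues of a finite principal graph.

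**Theorem 1.4.** *Suppose that $\mathcal P$ has index $(q+q^{-1})^2\ge5$, with $q>1$, and is $s$-supertransitive but not $(s+1)$-supertransitive, with $s\ge4$. Then every admissible number $t<q+q^{-1}$ satisfies*
$$t\le q^{\vartheta}+q^{-\vartheta},\qquad \vartheta=\tfrac12+\tfrac7s .$$

This is proved in §3, using the quadratic tangle $S\circ S$ of [Jon12]. A different criterion for a planar algebra to be Temperley-Lieb, based on annular multiplicities, appears in [BN26]. In §5 we show that accumulation of indices forces almost invariant vectors, and we finish the proof of Theorem 1.1.

We assume familiarity with planar algebras [Jon99] and unitary half-braidings [NY16]. We use the classification below index 5, and at the last step the skein theoretic classification of [JLR19].

## 2. Half-braidings

Throughout §§2–4, $\mathcal P$ is a 2-supertransitive subfactor planar algebra which is not Temperley-Lieb. Its index is $d=\delta^2\ge5$, where $\delta=q+q^{-1}$. Thus $q\ge(1+\sqrt5)/2$, and the quantum integers satisfy $q^m\le[m+1]\le 2q^m$ and $[m+1]\ge q[m]$. Let $U_m$ be the Chebyshev polynomial with $U_m(\delta)=[m+1]$.

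We regard $\mathcal P$ as a unitary 2-category generated by $X$. We write $X^m$ for an alternating product of $m$ copies of $X$ and $\bar X$, with either shading, and $X_m$ for the image of the Jones-Wenzl projection $f^{(m)}$. We use the following notation.

- $E_i$ is the $i$-th cup-cap diagram.
- $\mathcal E_L$ and $\mathcal E_R$ are the unnormalized left and right partial traces.
- $\mathcal F$ is the one-click rotation, and $\rho=\mathcal F^2$.
- $\langle a,b\rangle=\operatorname{Tr}(b^*a)$, with norm $\|\cdot\|_2$, while $\|\cdot\|$ is the operator norm.

Let $n\ge3$ be the least integer with $\mathcal P_n\ne TL_n$. Put $f=f^{(n)}$ and $A=f\mathcal P_nf$. Then $f$ is central in $\mathcal P_n$, and $A=\mathbb Cf\oplus W$, where $W\neq0$ is the perpendicular complement of Temperley-Lieb. Elements of $W$ are uncappable. Let $\operatorname{tr}$ be the normalized trace on $A$.

**Definition 2.1.** A number $t\in[0,\delta]$ is *admissible* if there are an ind-object $Z$ (with one component for each shading), a unitary half-braiding $\sigma_Y:Z\otimes Y\to Y\otimes Z$, and isometries $\xi:1\to Z$ (one for each shading), such that a closed string around $\xi$ equals $t\xi$. The closed string crosses the $Z$-strand once.

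We use two standard facts.

1. If the principal graph $\Gamma$ is finite, its positive eigenvalues are admissible. Indeed, for $Z=\bigoplus_{\alpha\in\Gamma}\bar\alpha\otimes\alpha$ with its canonical half-braiding, $\operatorname{Hom}(1,Z)=\ell^2(\Gamma)$ and the closed string acts as the adjacency matrix.
2. $\mathcal P$ has property (T) if and only if $\delta$ is isolated among the admissible numbers [PV15, NY16, GJ16].

Fix $(Z,\sigma,\xi)$. Number the regions of $X^m$ by $0,\dots,m$ from left to right. Let $\xi_i:X^m\to Z\otimes X^m$ be the isometry which inserts $\xi$ in region $i$ and carries it to the left. Then $\varphi=\xi_0^*\xi_m$ is a natural endomorphism, so it acts by a scalar $\varphi(\alpha)$ on each simple object, and $\varphi(\bar\alpha)=\overline{\varphi(\alpha)}$. Replacing $Z$ by $Z\oplus\bar Z$, we may assume that $\varphi$ is real.

We have $\xi_i^*\xi_j=\varphi_{[i,j]}$, where the subscript means that $\varphi$ acts on the strands between regions $i$ and $j$. On $X^m$,
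$$\operatorname{Tr}(\varphi)=t^m,\qquad \operatorname{Tr}(\varphi f^{(m)})=U_m(t).\tag{2.1}$$

The *bending* of $T:X^k\to Z\otimes X^k$ is the morphism $X^{2k}\to Z$ obtained by turning the upper strands down to the right. It has the same 2-norm as $T$.

**Lemma 2.2.** *Let $m=k+l$ and $w\in f^{(m)}\mathcal P_mf^{(m)}$. Let $B=\sum_{i\le k}c_i\xi_i$ and $B'=\sum_{i\ge k}c'_i\xi_i$, with real coefficients. Let $\eta$ and $\eta'$ be the bendings of*
$$f^{(k)}\Big(\sum c_i\xi_{k-i}\Big)f^{(k)}\quad\text{and}\quad f^{(l)}\Big(\sum c'_i\xi_{i-k}\Big)f^{(l)}.$$
*Let $\hat w:X^{2k}\to X^{2l}$ be $w$, rotated so that its $k$ upper left and $k$ lower left legs are the input. Then*
$$\operatorname{Tr}(wB^*B')=\operatorname{Tr}(\hat w\,\eta^*\eta').$$

*Proof.* For $i\le k\le j$, the diagram $\xi_i^*\xi_j$ consists of $m$ parallel strands and a $Z$-strand running from region $j$ to region $i$. Cut it along region $k$. One half consists of $l$ nested caps with $\xi$ at depth $j-k$. The other consists of $k$ nested cups with $\xi^*$ at depth $k-i$. The Jones-Wenzl projections are absorbed by $w$. □

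## 3. Quadratic tangles

The idea of this section is that a lowest weight vector identifies $X_{n-1}$ with a subobject of $X_{n+1}$. We show that $\varphi$ cannot distinguish this subobject from the rest of $X_{n+1}$, by rotating the corresponding projection through a right angle.

Take a nonzero $S\in W$ and regard it as a morphism $V:X_{n-1}\to X_{n+1}$. Since $X_{n-1}$ is simple, we may normalize so that $V^*V=f^{(n-1)}$. Put
$$w=VV^*-\frac{[n]}{[n+2]}f^{(n+1)}.$$
Then $\operatorname{Tr}(w)=0$ and $\|w\|_2^2\le[n]$. Both $\mathcal E_L^2w$ and $\mathcal E_R^2w$ are traceless endomorphisms of $X_{n-1}$, so
$$\mathcal E_L^2w=\mathcal E_R^2w=0.\tag{3.1}$$

**Lemma 3.1.** *If $2\le t\le\delta$, then $\operatorname{Tr}(w\varphi)\ge(d-t^2)\dfrac{[n]}{[n+2]}U_{n-1}(t)$.*

*Proof.* Let $C_j=U_{j+2}(\delta)U_j(t)-U_{j+2}(t)U_j(\delta)$. By naturality of $\varphi$ and (2.1), $\operatorname{Tr}(w\varphi)=C_{n-1}/[n+2]$. The recurrence $(t^2-2)U_j=U_{j+2}+U_{j-2}$ gives
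$$C_j-C_{j-2}=(d-t^2)\,U_j(\delta)U_j(t),\qquad C_{-1}=C_{-2}=0.$$
These increments are nonnegative, so $C_{n-1}$ is at least the last one. □

*Proof of Theorem 1.4.* Here $n=s+1$. We may assume $t=\lambda+\lambda^{-1}$ with $1\le\lambda<q$. Put $k=\lfloor(n-1)/2\rfloor\ge2$ and $l=n+1-k$. By (3.1),
$$\operatorname{Tr}(w\varphi)=\operatorname{Tr}\big(w\,(\xi_0-\xi_2)^*(\xi_{n+1}-\xi_{n-1})\big).$$
Apply Lemma 2.2. Since $1-\varphi(X_2)=(d-t^2)/[3]$, we have
$$\|\eta\|_2^2\le 2[k+1]\frac{d-t^2}{[3]},\qquad \|\eta'\|_2^2\le 2[l+1]\frac{d-t^2}{[3]}.$$

Since $2k<n$, the positive operator $\hat w^*\hat w$ lies in Temperley-Lieb. It therefore acts by a scalar on each summand of $X_k\otimes X_k=X_0\oplus X_2\oplus\dots\oplus X_{2k}$. Because $\mathcal E_L^2w=0$, it vanishes on all but the last two summands. Its trace is $\|w\|_2^2$, so $\|\hat w\|^2\le[n]/[2k-1]$.

Now $|\operatorname{Tr}(w\varphi)|\le\|\hat w\|\|\eta\|_2\|\eta'\|_2$. Comparing with Lemma 3.1 and cancelling $d-t^2$ gives
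$$\lambda^{s}\le U_{n-1}(t)\le 2\,\frac{[n+2]}{[3]}\sqrt{\frac{[k+1][l+1]}{[n][2k-1]}}\le 8q^{\,n+1-k}\le 8q^{(s+5)/2}.$$
Finally, $8\le q^{9/2}$. □

## 4. Cocycles

A sequence of subfactor planar algebras of bounded index has a limit along any free ultrafilter. Its box spaces consist of bounded sequences modulo null sequences. The dimensions of the box spaces and the norms of the tangles are uniformly bounded, so the limit is again a subfactor planar algebra. Each of its box spaces has the same dimension as the corresponding box space of almost every term.

**Theorem 4.1.** *Let $\mathcal P^{(j)}$ be 2-supertransitive planar algebras, not Temperley-Lieb, with indices $\delta_j^2\in[5,D]$. Suppose that they have admissible numbers $t_j<\delta_j$ with $t_j/\delta_j\to1$. Then their limit $\mathcal P$ is $\mathcal H(N,1)$ for some $N\ge3$.*

Theorem 1.3 follows at once. For index at least 5, apply Theorem 4.1 to a constant sequence. Below 5, the classification shows that a 2-supertransitive planar algebra is Temperley-Lieb or has finite depth.

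By Theorem 1.4, no $\mathcal P^{(j)}$ with $j$ large is 15-supertransitive. So $\mathcal P$ is not Temperley-Lieb, and we use the notation of §2 for it. We will exclude $n\ge5$, then $n=4$, and then analyze $n=3$.

### 4.1. The limiting cocycle

We rescale almost invariant vectors to get a cocycle, as is done for groups in [Sha00]; see [PSV18] for the cohomology of tensor categories. Put $\epsilon_j=1-t_j/\delta_j$, and define
$$b_i=\lim_j\frac{\xi_i-\xi_{i-1}}{\sqrt{2\epsilon_j}},\qquad \psi=\lim_j\frac{1-\varphi}{\epsilon_j}.$$
We treat $b_i$ as a morphism $X^m\to Z\otimes X^m$, and think of it as a dot on strand $i$. Every identity below is the limit of an identity in the $\mathcal P^{(j)}$.

Each $b_i$ is an isometry. The sum $\beta=b_1+\dots+b_m$ is natural, and $\psi=\beta^*\beta\ge0$. By (2.1), $\operatorname{Tr}(\psi)=m\delta^m$ on $X^m$, and the average of $\psi$ on $X_m$ is $\psi_m=\delta U_m'(\delta)/U_m(\delta)$. With $\gamma=1/(d-1)$,
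$$\psi_1=1,\qquad \psi_2=2d\gamma,\qquad \psi_3=1+\frac{2d}{d-2},\qquad \psi_4=\frac{2d(2d-3)}{[5]}.$$
For $m<n$, $\psi$ is the scalar $\psi_m$ on $X_m$.

A closed string with one dot vanishes, since it is the limit of $(t_j-\delta_j)\xi/\sqrt{2\epsilon_j}$. Let $\hat b:X^2\to Z$ be the bending of a dotted strand. Then $\hat b^*\hat b$ is a 2-box which kills the cup and has trace $\delta$. Hence
$$\hat b^*\hat b=\delta\gamma f^{(2)}.\tag{4.1}$$

For a real vector $c=(c_0,\dots,c_m)$ with sum zero, let $B_c=\lim\sum c_i\xi_i/\sqrt{2\epsilon_j}$. Following the $Z$-strand gives, for $e\in\mathcal P_m$,
$$B_c^*B_{c'}=-\tfrac12\sum_{i,k}c_ic'_k\,\psi_{[i,k]},\qquad \langle B_ce,\,eB_{c'}\rangle=-\tfrac12\sum_{i,k}c_ic'_k\,\langle\Psi_{ik}e,e\rangle.\tag{4.2}$$
Here $\Psi_{ik}$ attaches $\psi$ to the arc formed by the first $i$ upper legs and the first $k$ lower legs of $e$. Attaching $\psi$ to the complementary arc has the same effect.

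If $(e_{kl})$ are matrix units for a block of $A$, then
$$\sum_{k,l}\langle B_ce_{kl},\,e_{kl}B_c\rangle=\Big\|\sum_ke_{1k}B_ce_{k1}\Big\|_2^2\ge0.\tag{4.3}$$
This positivity is related to the Schur product criterion of [LPW21].

For a minimal projection $p\in A$, let $y$ be the value of $\psi$ on $p$, let $K$ be the size of its block, and put
$$\tau=\operatorname{tr}(p),\qquad \mu=\frac{\delta\operatorname{Tr}(p)}{K\,[n]}.$$

**Lemma 4.2.** *We have $(y+1-\psi_{n-1})^2\le4\gamma(\mu-1)y$. In particular $y>0$ and $\mu\ge1$.*

*Proof.* For $e\in A$ we have $\mathcal E_Le=\operatorname{Tr}(e)f^{(n-1)}/[n]$, so
$$\langle\Psi_{11}e,e\rangle=\psi_2\Big(\|e\|_2^2-\frac{|\operatorname{Tr}e|^2}{\delta[n]}\Big).\tag{4.4}$$
Take matrix units with $e_{11}=p$, and put $u=\sum_ke_{1k}b_1e_{k1}$. Equations (4.2)–(4.4) give
$$\|u\|_2^2=\gamma K^2(\mu-1)\operatorname{Tr}(p).$$
Naturality of $\beta$ and (4.2) give
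$$\langle u,\beta p\rangle=\tfrac12K(y+1-\psi_{n-1})\operatorname{Tr}(p),\qquad\|\beta p\|_2^2=y\operatorname{Tr}(p).$$
Now apply Cauchy–Schwarz. The last claim holds because $\psi_{n-1}>1$. □

For the next two subsections, let $\eta:X_2\otimes X_2\to Z$ be the bending of $f^{(2)}b_2f^{(2)}$.

**Lemma 4.3.** *Suppose $n\ge4$. On $X_2\otimes X_2=X_0\oplus X_2\oplus X_4$ we have*
$$\eta^*\eta=0\oplus\frac4{(d-1)(d-2)}\oplus h,$$
*where $h\ge0$ has normalized trace $v=\dfrac{d(d-4)}{(d-2)[5]}$.*

*Proof.* Put $a_i=f^{(2)}b_if^{(2)}$. Expand $f^{(2)}=1-E_1/\delta$. By (4.1), $\|a_1\|_2^2=\|a_2\|_2^2=d-2$. Since $\beta E_1=E_1\beta=0$ and dotted loops vanish,
$$\mathcal E_Ra_1=(\delta-2/\delta)\,b_1,\qquad \mathcal E_Ra_2=(2/\delta)\,b_1.$$
So $a_2-\frac2{d-2}a_1$ has zero partial trace, and its bending is supported on $X_4$. The bending of $a_1$ factors through $\hat b$, so it is supported on $X_2$.

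The two parts of $\eta$ therefore have squared 2-norms $4/(d-2)$ and $d(d-4)/(d-2)$. There are no cross terms, because $\operatorname{Hom}(X_2,X_4)=0$ when $n\ge4$. □

### 4.2. The case $n\ge5$

**Lemma 4.4.** *We have $n\le4$.*

*Proof.* Suppose $n\ge5$. Then $X_4$ is simple, so $h=v$, and Lemma 4.3 gives $\|\eta\|^2\le1/(d-2)$.

Let $p\in A$ be minimal, in either shading. Then $S=p-\tau f$ is uncappable, so
$$\operatorname{Tr}(p)\,(y-\psi_n)=\operatorname{Tr}(S\psi)=2\operatorname{Tr}(S\,b_1^*b_n).$$
By Lemma 2.2 with $k=2$, this has modulus at most $2\sqrt{\operatorname{Tr}(p)}\,\|\eta\|\sqrt{[n-1]}$. Since $\operatorname{Tr}(p)\ge[n]/\delta$, we obtain
$$|y-\psi_n|\le2\|\eta\|\sqrt{\delta/q}.\tag{4.5}$$

Now take $w$ as in §3. By (3.1) and (4.2),
$$\operatorname{Tr}(w\psi)=2\operatorname{Tr}\big(w\,b_1^*(b_n+b_{n+1})\big)+\operatorname{Tr}\big((\mathcal E_Lw)\psi\big).$$
By Lemma 2.2 with $k=2$, the first term has modulus at most $2[n]\|\eta\|\sqrt{\psi_2}$. The element $\mathcal E_Lw$ is a positive element of $A$ of trace $[n]$, minus a multiple of $f$ with the same trace. So by (4.5) the second term has modulus at most $2[n]\|\eta\|\sqrt{\delta/q}$.

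On the other hand, Lemma 3.1 and $[n+2]\le(d-2)[n]$ give $-\operatorname{Tr}(w\psi)\ge2d[n]/(d-2)$ in the limit. Therefore
$$\frac d{\sqrt{d-2}}\le\sqrt{\psi_2}+\sqrt{\delta/q}\le\sqrt{2.5}+\sqrt{1.39}<2.8.$$
But the left side is at least $2\sqrt2>2.8$. □

### 4.3. The case $n=4$

Here $h$ could concentrate on a small projection. We play this possibility against Lemma 4.2.

**Lemma 4.5.** *We have $n\ne4$.*

*Proof.* Suppose $n=4$. Let $p_0$ be a minimal projection of $A$ with the least normalized trace $\tau_0$. Then $\tau_0\le\frac12$. Put
$$\theta=v/\tau_0,\qquad y_0=\psi_3-1=\frac{2d}{d-2}.$$
A direct calculation gives $\psi_4+2v=2y_0$.

Let $a=\psi f-\psi_4f\in W$. By Lemma 2.2 with $k=l=2$,
$$\|a\|_2^2=2\operatorname{Tr}(a\,b_1^*b_4)=-2\operatorname{Tr}\big(\hat a\,(h-vf)\big).$$
Hence $\|a\|_2\le2\|h-vf\|_2$. Since $0\le h\le\theta$, it follows that $\operatorname{tr}(a^2)\le4v^2(1-\tau_0)/\tau_0$. For any minimal projection $p$, Cauchy–Schwarz applied to $a$ and $p-\tau f$ gives $(y-\psi_4)^2\le\operatorname{tr}(a^2)(1-\tau)/\tau$. Thus
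$$y\ge\psi_4-2v\frac{1-\tau_0}{\tau_0}=2(y_0-\theta)\quad\text{for every }p.\tag{4.6}$$

We claim that $\theta<\frac23$. Put $m=\delta\operatorname{Tr}(p_0)/[4]$, so that
$$\theta=\frac{d(d-4)}{(d-2)^2m}<\frac1m.$$
Write the value of $\psi$ on $p_0$ as $y_0(1+u)$, where $u>-1$. Then (4.6) and Lemma 4.2 give
$$m(1-u)\le1-\frac2{d-2},\qquad m\ge1+\frac{du^2}{2(1+u)}.$$
If $u\le\frac35$, the second inequality gives
$$m(1-u)\ge1-u+\frac{du^2}8\ge1-\frac2d,$$
which contradicts the first. So $u>\frac35$, and $m>1+d/9>\frac32$. This proves the claim.

Now take $c=(-1,0,2,0,-1)$. Since $\langle B_cp_0,p_0B_c\rangle=\|p_0B_cp_0\|_2^2\ge0$, equation (4.2) gives
$$\operatorname{Tr}(\psi p_0)+2\langle\Psi_{22}p_0,p_0\rangle\le4\psi_2\operatorname{Tr}(p_0).$$
By (4.6), $\psi\ge2(y_0-\theta)f$. Also $\|f\rho^{\pm1}(p_0)\|_2^2\ge(1-\tau_0)\operatorname{Tr}(p_0)$, because the right side is the squared norm of the component of $p_0$ in $W$. Hence
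$$(3-2\tau_0)(y_0-\theta)\le2\psi_2.$$
But
$$(3-2\tau_0)(y_0-\theta)=2(y_0-2v)+(1-2\tau_0)(y_0-3\theta)\ge2(y_0-2v).$$
Finally, $y_0-2v>\psi_2$, since this inequality is equivalent to $[5]=d^2-3d+1>(d-1)(d-4)$. This is a contradiction. □

### 4.4. The case $n=3$

Now the inequalities must be sharp, since $SU(N)$ satisfies them. Define a central self-adjoint element $x\in A$ by
$$\psi=1+2\gamma(d+x)f\qquad\text{on }X^3.$$
Its normalized trace is $\bar x=d/(d-2)$. Put $x_0=x-\bar xf\in W$. Because $\psi(\bar\alpha)=\psi(\alpha)$, the rotation $\mathcal F^3$ exchanges the elements $x$ for the two shadings. Define
$$R=E_1+E_2-\delta+\delta^{-1}(d+x)f.$$
Then (4.2) gives
$$b_1^*b_2=\gamma(1-\delta E_1),\qquad b_1^*b_3=\gamma(\delta R-1).\tag{4.7}$$
Expanding $f=1-\delta\gamma(E_1+E_2)+\gamma(E_1E_2+E_2E_1)$, we find $R=R_0+x_0/\delta$, where
$$R_0=\frac{\delta(1+E_1E_2+E_2E_1)-2(E_1+E_2)}{d-2}$$
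is invariant under rotation. We will show that $R$ is a triple crossing.

**Lemma 4.6.** *We have $\|\bar xf+\rho(x_0)\|\le\delta$. In particular, $\operatorname{tr}(x^2)\le d$.*

*Proof.* Up to sign, the one-click rotation of $b_1^*b_3$ is $(1\otimes\hat b^*)\sigma_X(\hat b\otimes1)$ or its adjoint. By (4.1) it has norm at most $\delta\gamma$. Multiply it by $f$, which kills the rotation of the identity. By (4.7) the result is $\gamma(\bar xf+\rho^{\pm1}(x_0))$. The two signs give adjoint elements. □

Next take $B=b_1-b_3$, corresponding to $c=(-1,1,1,-1)$. For $e\in A$, put
$$e^\pm=f\rho^{\pm1}(e)=\rho^{\pm1}\big(e-\operatorname{tr}(e)f\big)+\gamma\operatorname{tr}(e)f.$$
We list the contributions to $\langle Be,eB\rangle$ in (4.2).

- The pairs with $i+k\in\{1,5\}$ contribute $2\|e\|_2^2$.
- The pairs $(0,2),(2,0),(1,3),(3,1)$ contribute $2\psi_2\|e\|_2^2$.
- The pairs $(1,1),(2,2)$ together contribute the negative of (4.4).
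- The pairs with $i+k=3$ attach $\psi$ to $e$ (twice), to $\rho(e)$, and to $\rho^{-1}(e)$.

Adding these gives
$$\frac{\langle Be,eB\rangle}{2\gamma}=\delta\gamma|\operatorname{Tr}e|^2-\operatorname{Tr}(x\,e^*e)-\frac12\sum_\pm\operatorname{Tr}\big((d+x)\,e^{\pm*}e^\pm\big).\tag{4.8}$$

Let $r=\dim A$. List the values of $(x,\mu)$ on the blocks of $A$ as $(x_1,\mu_1),\dots,(x_r,\mu_r)$, repeating a block of size $K$ exactly $K^2$ times.

**Lemma 4.7.** *We have $\sum_i(d+2x_i)\le2d$.*

*Proof.* By (4.3), the sum of (4.8) over an orthonormal basis of $A$ is nonnegative. Compute it in a basis adapted to $A=\mathbb Cf\oplus W$. The vector $f/\sqrt{[4]}$ contributes $d(1-\gamma)-(1+\gamma)\bar x$. Since $\rho$ is unitary on $W$, that summand contributes $-d(r-1)-2(\sum x_i-\bar x)$. As $(1-\gamma)\bar x=d\gamma$, the total is $2d-\sum(d+2x_i)$. □

**Lemma 4.8.** *We have $r=2$.*

*Proof.* The weights $\mu_i$ are proportional to the trace and have sum $d(d-2)/(d-1)$. So Lemma 4.6 gives
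$$\sum_i\mu_i(x_i-2)^2\le C:=\frac{d(d-4)(d+2)}{d-1}<d(d-1).\tag{4.9}$$
We claim that if $x_i=-z\le0$, then
$$\mu_i(z+2)^2>C\min\Big(1,\frac{2z}{d+2}\Big).\tag{4.10}$$

If $z\ge d-\frac52$, this follows from $\mu_i\ge1$. For smaller $z$ we use Lemma 4.2, which reads
$$\mu_i\ge\frac{(d-z)^2+d}{3d-1-2z}.$$
Apply the inequality $g^2\ge8dg-16d^2$ to $g=(d-z)(z+2)$. This gives
$$\mu_i(z+2)^2\ge\frac{d\,Q(z)}{3d-1-2z},\qquad Q(z)=8dz-7z^2-12z+4.$$

For $0\le z\le\frac d2+1$, it now suffices to check that
$$(d-1)(8d-7z-12)-2(d-4)(3d-1-2z)\ge0.$$
This expression is linear in $z$. Its values at the endpoints are $2(d+1)(d+2)$ and $\frac12(d-5)(d+2)$.

For $\frac d2+1\le z\le d-\frac52$, it suffices to check that $Q(z)>(C/d)(3d-1-2z)$. The difference is concave, and we have just treated the left endpoint. At the right endpoint, $Q=d^2+3d-\frac{39}4$, while the other side is less than $d^2+3d-13$. This proves (4.10).

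Suppose $r\ge3$. Then $\sum x_i\le-d/2$ by Lemma 4.7. Some $x_i$ is at least $\bar x>1$, so the negative $x_i$ have sum less than $-(\frac d2+1)$. Summing (4.10) over them contradicts (4.9). □

**Lemma 4.9.** *The element $R$ is a self-adjoint unitary and is invariant under rotation. The dimensions of the two vertices at depth 3 differ by $d$.*

*Proof.* Let $x_1\le\bar x\le x_2$ be the values of $x$. Let $p$ be the minimal projection belonging to $x_1$, and put $\tau=\operatorname{tr}(p)$ and $z=-x_1$. Since $W$ is one-dimensional, $\rho$ acts on it by a root of unity $\omega$.

Lemma 4.7 says that $x_2\le z$. Hence $z>0$, and $\bar x=-\tau z+(1-\tau)x_2$ gives
$$2\tau\le1-\bar x/z.\tag{4.11}$$
Lemma 4.6 gives
$$z\le|\bar x-\omega(\bar x+z)|\le\delta,\tag{4.12}$$
with equality on the left only if $\omega=1$.

Now put $e=p$ in (4.8). Using $(p-\tau f)^2=(1-2\tau)p+\tau^2f$ and dividing by $\operatorname{Tr}(p)$, we get
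$$0\le2(1-\gamma)\tau(d-z)-(d-2z)-2\gamma\tau(\bar x+z)(1-\operatorname{Re}\omega).$$
Drop the last term and substitute (4.11). This gives
$$(d-1)z(d-2z)\le\big((d-2)z-d\big)(d-z),$$
which simplifies to $z^2\ge d$.

By (4.12), $z=\delta$ and $\omega=1$. Equality must also hold in (4.11), so $x_2=\delta$. Thus $R$ has eigenvalues $\pm1$ on $A$. On the complementary ideal it equals $E_1+E_2-\delta$, which also has eigenvalues $\pm1$. Since $\omega=1$, the rotation $\mathcal F$ exchanges the elements $R$ for the two shadings. Finally, the two dimensions differ by $[4]\bar x/\delta=d$. □

### 4.5. Recognizing $SU(N)$

Let $S\circ S$ denote the 4-box obtained by joining two copies of a 3-box $S$ along two strands. We use the following case of the classification of Jones, Liu and Ren.

**Theorem 4.10** ([JLR19]). *Let $\mathcal Q$ be a subfactor planar algebra of index greater than 4, generated by an uncappable 3-box $S$, with $\dim\mathcal Q_3=6$. Suppose that $S$ satisfies Thurston's relations in the following form: for each shading, $S\circ S-\rho(S\circ S)$ is a linear combination of diagrams with at most one $S$. Then $\mathcal Q\cong\mathcal H(N,\kappa)$ with $N\ge3$, where either $\kappa\ge1$, or $\kappa=e^{\pi i/\ell}$ with $\ell\ge N+3$.*

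In $\mathcal H(N,\kappa)$ the vertices at depth 3 have dimensions $\delta\big([N]_\kappa[N\pm1]_\kappa/[2]_\kappa-1\big)$, where $\delta=[N]_\kappa$. These differ by
$$d\cdot\frac{|\kappa^N+\kappa^{-N}|}{\kappa+\kappa^{-1}}.\tag{4.13}$$
In the range of Theorem 4.10, this equals $d$ only when $\kappa=1$.

*Proof of Theorem 4.1.* By Lemmas 4.4 and 4.5, $n=3$. Since $R$ is unitary and invariant under rotation, attaching $\psi$ to any $k\le3$ consecutive legs of $R$ and pairing with $R$ gives $k\delta^3$. So (4.2) gives, for $i=1,2,3$,
$$\langle b_iR,Rb_{4-i}\rangle=-\tfrac12(2+2-3-3)\delta^3=\delta^3.$$
Both vectors have squared norm $\delta^3$. Hence $b_iR=Rb_{4-i}$.

Let $R_i$ denote $R$ acting on strands $i,i+1,i+2$. Then $R_1$ commutes with $b_2$, and by naturality it commutes with $b_4$. By (4.7) it commutes with $R_2$. Since $R_2R_1$ is a two-click rotation of $R_1R_2$, the element $x_0$ satisfies Thurston's relations.

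Let $\mathcal Q\subseteq\mathcal P$ be the planar subalgebra generated by $x_0$. Theorem 4.10, Lemma 4.9 and (4.13) show that $\mathcal Q\cong\mathcal H(N,1)$. Under this isomorphism, $R$ is the flip of the first and third tensor factors: both act on $A$ by $+1$ on the larger projection and by $-1$ on the smaller, and both equal $E_1+E_2-\delta$ on the complementary ideal.

It remains to show that $\mathcal Q=\mathcal P$. For $i<k$ we have $b_i^*b_{k+2}=R_k\,b_i^*b_k\,R_k$. Together with (4.7), this shows that $\psi=\sum_{i,k}b_i^*b_k$ lies in $\mathcal Q$. These are the usual formulas for the quadratic Casimir of $\mathfrak{su}(N)$, normalized to be 1 on $\mathbb C^N$. So $\psi$ is the Casimir.

The projection onto its kernel in $X^{2m}$ is therefore $\sum_\alpha u_\alpha u_\alpha^*$, where the $u_\alpha:1\to X^{2m}$ lie in $\mathcal Q$. By naturality, every $u:1\to X^{2m}$ in $\mathcal P$ is killed by $\psi$. Hence $u=\sum_\alpha u_\alpha(u_\alpha^*u)\in\mathcal Q$. □

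## 5. Cyclotomicity

The index $d$ of a finite depth subfactor is a cyclotomic integer [ENO05]. Its Galois conjugates are eigenvalues of the square of the adjacency matrix, so they lie in $[0,d]$. This alone does not restrict limit points very much: the numbers $m+2\cos(2\pi/\ell)$ have these properties for every integer $m\ge2$. It does show that when indices accumulate, their conjugates accumulate with them.

The next lemma is a standard equidistribution argument; compare [CMS11, CG15]. It uses Loxton's theorem [Lox72]: a cyclotomic integer whose conjugates are bounded by $D$ is a sum of at most $L(D)$ roots of unity.

**Lemma 5.1.** *Let $d_j\to d$ be distinct cyclotomic integers, and suppose that all conjugates of $d_j$ lie in $[0,d_j]$. After passing to a subsequence, $d_j<d$, and there are conjugates $d'_j<d_j$ of $d_j$ with $d_j'\to d$.*

*Proof.* Passing to a subsequence, write $d_j=F(\zeta_j)$, where $F(z)=z_1+\dots+z_L$ and $\zeta_j\in(S^1)^L$ is a torsion point. By a diagonal argument, we may assume that for each $k\in\mathbb Z^L$ the root of unity $\zeta_j^k$ either is eventually equal to a constant $\chi(k)$, or has order tending to infinity.

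The $k$ of the first kind form a subgroup $\Lambda$, and $\mathbb Z^L/\Lambda$ is torsion free. Hence
$$T=\{z\in(S^1)^L: z^k=\chi(k)\text{ for all }k\in\Lambda\}$$
is connected. It contains $\zeta_j$ for large $j$.

Let $\mathbb K$ be the cyclotomic field generated by the values of $\chi$. The orbit $O_j$ of $\zeta_j$ under $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb K)$ lies in $T$. For a root of unity $\zeta$, the trace from $\mathbb K(\zeta)$ to $\mathbb K$ is zero or a root of unity. So for $k\notin\Lambda$, the average of $z^k$ over $O_j$ has modulus at most $[\mathbb K(\zeta_j^k):\mathbb K]^{-1}$, which tends to zero. By Weyl's criterion, the $O_j$ equidistribute in $T$.

The sets $F(O_j)$ consist of conjugates of $d_j$, and they become dense in $F(T)$. Thus $F(T)$ is a closed interval contained in $[0,d]$. It contains the distinct numbers $d_j$ for large $j$, so it has positive length and right endpoint $d$. Both claims follow. □

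*Proof of Theorem 1.1.* Suppose that the theorem fails. Then there are 2-supertransitive finite depth planar algebras $\mathcal P^{(j)}$, with distinct indices $d_j\in(4,D]$, none of which contains any $\mathcal H(N,e^{\pi i/\ell})$ with $3\le N\le\ell-3$. By the classification below 5 we may assume that $d_j\ge5$. We may also assume that $d_j\to d$ and that the conclusions of Lemma 5.1 hold.

The numbers $t_j=\sqrt{d_j'}$ are eigenvalues of the principal graphs, so they are admissible. By Theorem 4.1, the limit $\mathcal P$ is $\mathcal H(N,1)$ for some $N\ge3$. In particular $d=N^2$. For almost all $j$, the space $\mathcal P^{(j)}_3$ is therefore spanned by Temperley-Lieb and a single uncappable element $S_j$.

We check Thurston's relations for $S_j$. The 4-box space of $\mathcal H(N,1)$ is spanned by the 24 matchings of four incoming and four outgoing points, which alternate around a circle. Only two of these join no pair of adjacent points, and each of those two is fixed by $\rho$. So $\rho$ acts trivially on the uncappable 4-boxes of $\mathcal P$, in either shading.

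The same holds in $\mathcal P^{(j)}$ for almost all $j$. Otherwise, since $\rho^4=1$, there would be uncappable unit eigenvectors with a fixed eigenvalue other than 1, and their limit would be such a vector in $\mathcal P$. The uncappable 4-boxes form the perpendicular complement of the annular consequences of $\mathcal P_3^{(j)}$. Hence $S_j\circ S_j-\rho(S_j\circ S_j)$ is a combination of diagrams with at most one $S_j$.

By Theorem 4.10, $S_j$ generates a planar subalgebra $\mathcal H(N_j,\kappa_j)$ with $N_j\ge3$. By our choice of $\mathcal P^{(j)}$, we must have $\kappa_j\ge1$. The difference of the dimensions at depth 3 tends to $d$, so (4.13) forces $\kappa_j\to1$.

On the other hand, $N_j\le[N_j]_{\kappa_j}=\sqrt{d_j}<N$, so $N_j\le N-1$. Then $\lim\sqrt{d_j}=\lim[N_j]_{\kappa_j}\le N-1$, which contradicts $d=N^2$. □

*Proof of Corollary 1.2.* The indices below 4 accumulate only at 4. By the symmetry $N\leftrightarrow\ell-N$, we may take $N\le\ell/2$ in Theorem 1.1. Then $\sin(N\pi/\ell)/\sin(\pi/\ell)\ge2N/\pi$, so only finitely many $N$ occur below a given index. For each $N\ge2$, the Jones–Wenzl subfactors have distinct indices which increase to $N^2$. This proves the first claim. The second holds because $\mathcal H(N,e^{\pi i/\ell})$ is not 3-supertransitive when $3\le N\le\ell-3$. □
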